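\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cTF}{c_{\mathrm{TF}}}
\newcommand{\one}{\mathbf{1}}
\allowdisplaybreaks

\begin{document}

\title{Lieb--Thirring Inequalities around Inhomogeneous Fermi Gases and Ground States of Large Fermionic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Lieb--Thirring inequality around an arbitrary inhomogeneous Fermi gas in every dimension $d\ge2$. For any potential $V\ge0$, the energy of a fermionic state exceeds the semiclassical ground state energy, taken with its exact constant, by a multiple of the distance between its density and the Thomas--Fermi density, up to an error $C\|\nabla V^{d/4}\|_2^2$. As a consequence, Weyl's law for eigenvalue sums holds with the optimal remainder for potentials with only one weak derivative. For small attractive strength, we also obtain a sharp inequality that interpolates between the Berezin--Li--Yau inequality and the Lieb--Thirring conjecture, and we determine the energy of the $L^2$-critical fermionic nonlinear Schr\"odinger system with Coulomb potential up to an error bounded in the particle number.
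\end{abstract}

\tableofcontents

\section{Introduction}

Consider $N$ spinless fermions with an attractive $L^2$-critical self-interaction in the field of nuclei at distinct points $y_1,\dots,y_K\in\R^3$. Their ground state energy is
\begin{equation}\label{Ea}
E_a(N):=\inf\Big\{\mathcal E_a(\gamma):\ \gamma=\sum_{i=1}^N|u_i\rangle\langle u_i|,\ u_i\in H^1(\R^3),\ (u_i,u_j)=\delta_{ij}\Big\},
\end{equation}
where $\rho_\gamma(x)=\gamma(x,x)$ and
\[
\mathcal E_a(\gamma):=\Tr(-\Delta-V_C)\gamma-a\int_{\R^3}\rho_\gamma^{5/3}dx,\qquad V_C(x):=\sum_{k=1}^K\frac1{|x-y_k|}.
\]
Chen, Guo and Zhang \cite{CGZ} showed that minimizers exist exactly when $a<a_N^*$, where $a_N^*$ is the finite-rank Lieb--Thirring constant of \cite{FGL}. They also described the collapse as $a\nearrow a_N^*$ for $N=2,3$. We are interested in estimates that remain sharp when $N$ is large.

We work in $\R^d$ and set $p:=1+2/d$. A \emph{density matrix} is a trace class operator $0\le\gamma\le1$ on $L^2(\R^d)$ with $\Tr(-\Delta\gamma)<\infty$. The Lieb--Thirring inequality \cite{LT} states that every density matrix satisfies
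\begin{equation}\label{LT}
\Tr(-\Delta\gamma)\ge c_{\rm LT}\int\rho_\gamma^p\,dx,
\end{equation}
with a best constant $c_{\rm LT}>0$. For $d=3$ one has $c_{\rm LT}=\lim_Na_N^*$. The free Fermi gas with chemical potential $t$ has density and pressure
\[
r(t):=(2\pi)^{-d}|B_1|\,t_+^{d/2},\qquad e(t):=\tfrac{2}{d+2}\,t\,r(t),
\]
and the Thomas--Fermi constant is defined by $t\,r(t)-e(t)=\cTF\,r(t)^p$. Lieb and Thirring conjectured that $c_{\rm LT}=\cTF$ for $d\ge3$. The sharp constant for $d=1$ was recently found in \cite{RS}. The matrix version \cite{OA}, combined with the lifting argument of \cite{LW}, gives $c_{\rm LT}\ge(3/4)^{1/d}\cTF$.

To compare a density $\rho$ with a reference density $\varrho$, we use
\[
\cD(\rho|\varrho):=\rho^p-\varrho^p-p\varrho^{p-1}(\rho-\varrho).
\]
For $d\ge2$ this is comparable to $(\rho^{p/2}-\varrho^{p/2})^2$, and also to $\min\{\varrho^{p-2}|\rho-\varrho|^2,|\rho-\varrho|^p\}$. For $V\ge0$ we have the pointwise identity
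\begin{equation}\label{Breg}
\cTF\,\rho^p-V\rho+e(V)=\cTF\,\cD\big(\rho|r(V)\big).
\end{equation}
The conjecture is therefore equivalent to
\begin{equation}\label{conj}
\Tr(-\Delta-V)\gamma+\int e(V)\,dx\ \ge\ \cTF\int\cD\big(\rho_\gamma|r(V)\big)dx .
\end{equation}
This says two things: the semiclassical energy $-\int e(V)$ is a lower bound, and the density of a state of low energy is close to $r(V)$.

Two kinds of results in this direction are known. Frank, Lewin, Lieb and Seiringer \cite{FLLS} proved an inequality of this type, with a smaller constant on the right, around the homogeneous Fermi gas in $d\ge2$. They also treated periodic backgrounds under additional assumptions. Nam \cite{Nam} and Seiringer and Solovej \cite{SS} proved \eqref{LT} with the constant $(1-\varepsilon)\cTF$ and an error involving $\nabla\sqrt{\rho_\gamma}$, whose coefficient diverges as $\varepsilon\to0$. Related upper bounds are in \cite{LLS}.

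\subsection{Main results}

Our main theorem establishes both features of \eqref{conj} for arbitrary $V$ and $\gamma$, with no loss in the semiclassical term. The error depends only on
\[
W(V):=\int_{\R^d}\big|\nabla V_+^{d/4}\big|^2dx .
\]

\begin{thm}\label{th1}
Let $d\ge2$. There are constants $\kappa_d,C_d>0$ such that, for every $0\le V\in L^{1+d/2}(\R^d)$ with $W(V)<\infty$ and every density matrix $\gamma$,
\begin{equation}\label{main}
\Tr(-\Delta-V)\gamma+\int e(V)\,dx\ \ge\ \kappa_d\int\cD\big(\rho_\gamma|r(V)\big)dx-C_d\,W(V).
\end{equation}
\end{thm}

\begin{rem}
(1) For $V=0$, \eqref{main} is \eqref{LT} with the constant $\kappa_d$. For $V$ constant on a large ball, it gives the inequality of \cite{FLLS} per unit volume. The latter fails for $d=1$ because of the Peierls instability \cite{FLLS}, so the assumption $d\ge2$ is necessary.

(2) The error in \eqref{main} does not involve $\gamma$. This distinguishes it from the bounds of \cite{Nam,SS}, and it is what allows us to minimize over $\gamma$.

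(3) We do not prove the Lieb--Thirring conjecture, which is the case $\kappa_d=\cTF$, $C_d=0$. We make no attempt to compute our constants.
\end{rem}

The first consequence is a non-asymptotic form of Weyl's law. We write $t_-=\max\{-t,0\}$.

\begin{thm}\label{th2}
Let $d\ge2$, and let $V\in L^1_{loc}(\R^d)$ be real with $V_+\in L^{1+d/2}$ and $W(V)<\infty$. Let $\rho_\hbar$ be the density of $\one(-\hbar^2\Delta-V<0)$. Then, for all $\hbar>0$,
\begin{gather}
\Big|\hbar^d\,\Tr(-\hbar^2\Delta-V)_--\int e(V)\,dx\Big|\le C_d\,\hbar^2\,W(V),\label{weyl}\\
\int\cD\big(\hbar^d\rho_\hbar|r(V)\big)dx\le C_d\,\hbar^2\,W(V).\label{locweyl}
\end{gather}
Suppose in addition that $|\{V>-t_0\}|<\infty$ and $\sup_{|t|\le t_0}W(V+t)<\infty$ for some $t_0>0$. Then the number of negative eigenvalues is $\hbar^{-d}\int r(V)\,dx+O(\hbar^{1-d})$ as $\hbar\to0$.
\end{thm}

\begin{rem}
The orders $\hbar^{2-d}$ for the sum and $\hbar^{1-d}$ for the number are optimal, as the harmonic oscillator in $d\ge3$ shows. For smooth potentials such remainders are classical, see \cite{HR}. Mikkelsen \cite{Mik} obtained them for the sum when $V\in C^{2,1}$ and $d\ge4$, and for the number when $V\in C^{1,1/2}$ and $d\ge3$. Bronstein and Ivrii \cite{BI} treat the number when $\nabla V$ has a logarithmic modulus of continuity. Rates in the local Weyl law for non-smooth potentials are studied in \cite{CL}.

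For $d\ge4$, all of Theorem \ref{th2} applies as soon as $(V+t_0)_+\in H^1\cap L^\infty$ has compact support. In particular $V$ may be discontinuous. For $d=3$, an integration by parts gives $W(V)\le C\int V_+^{1/2}|\Delta V|$, so a $C^2$ potential with $\{V\ge-t_0\}$ compact needs no non-criticality condition.
\end{rem}

The next result concerns the $L^2$-critical energy on a domain. After decreasing $\kappa_d$, we may use the same constant as in Theorem \ref{th1}.

\begin{thm}\label{th3}
Let $d\ge2$ and $0\le a\le\kappa_d$. There is $c_d>0$ such that, for every open set $\Omega\subset\R^d$ of finite measure and all $L^2$-orthonormal $u_1,\dots,u_N\in H_0^1(\Omega)$,
\begin{equation}\label{LY}
\sum_{i=1}^N\int|\nabla u_i|^2dx-a\int\Big(\sum_{i=1}^N|u_i|^2\Big)^pdx\ \ge\ \frac{(\cTF-a)N^{1+2/d}+c_dN^{1+1/d}}{|\Omega|^{2/d}} .
\end{equation}
\end{thm}

The constant $\cTF-a$ is sharp for every $\Omega$, by Weyl's law and Jensen's inequality. Without the last term, \eqref{LY} is the Berezin--Li--Yau inequality \cite{Ber,LiY} at $a=0$ and would be the Lieb--Thirring conjecture at $a=\cTF$. The last term has the order of the boundary term in Weyl's law. For $a=0$, corrections of lower order were given in \cite{Mel,KVW}.

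Finally we return to \eqref{Ea}. Since $\kappa_3\le c_{\rm LT}\le a_N^*$, minimizers exist for all $N$ when $0<a<\kappa_3$, by \cite[Theorem 1.1]{CGZ}.

\begin{thm}\label{th4}
Let $d=3$ and $0\le a<\kappa_3$. Set $Z:=K\cTF/(\cTF-a)$ and $\mu_N:=\frac14Z^2(3N)^{-2/3}$. There is a constant $C$, independent of $N$, such that
\begin{equation}\label{scott}
\Big|E_a(N)+\tfrac14KZ(3N)^{1/3}\Big|\le C,
\end{equation}
and the density $\rho_N$ of any minimizer satisfies
\[
\big\|\rho_N^{5/6}-r(Z/|x|-\mu_N)^{5/6}\big\|_2\le C.
\]
\end{thm}

Both functions in the last estimate have $L^2$ norm of order $N^{1/6}$. The error in \eqref{scott} has the order of the Scott correction, and it cannot be improved for $a=0$ and $K=1$.

\medskip
The proof of Theorem \ref{th1} has three steps.

The first step concerns potentials close to a constant. The spectral projections of $-\Delta-V$ are hard to control, because classical trajectories can return. We cut momentum space into windows of fixed size. In each window near the Fermi sphere, we replace $-\Delta$ by an operator whose waves all travel in one direction. Its spectral projections depend on $V$ in an essentially local way, for any bounded $V$. This gives the semiclassical energy up to $\|\nabla V\|_2^2$, but for a smoothed potential. The tools are positive commutators and minimal velocity bounds, in the spirit of \cite{Kato,HSS}.

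The second step removes the smoothing by showing that the excess energy controls the density. Low frequencies are handled by convexity. At the other frequencies, each dyadic energy scale could a priori contribute equally, which is the Peierls divergence. As in \cite{FLLS}, the curvature of the Fermi sphere removes it. The new difficulty is that the Fermi sphere varies roughly in space.

The third step passes to general $V$ by a partition of unity in the values of $V$, similar to those in \cite{LLS,SS}, and by a truncation of the density.

Section 2 carries out the first step. Section 3 contains the other two and proves Theorem \ref{th1}. Theorems \ref{th2}--\ref{th4} are derived in Section 4.

\section{One-Way Operators}

We write $P=-i\nabla$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Constants in Sections 2 and 3 depend only on $d$ and on displayed indices. An operator that is cut off to bounded momenta on both sides has a smooth kernel $X(x,y)=\langle\delta_x,X\delta_y\rangle$, and we set $\rho_X(x)=X(x,x)$.

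Throughout this section $v$ is real, $\|v\|_\infty\le1/8$ and $\nabla v\in L^2$. Its local oscillation is
\begin{equation}\label{sigma}
\sigma(x)^2:=\int\langle y\rangle^{-d-3}|v(x+y)-v(x)|^2dy,\qquad\text{so that}\quad\sigma\le C,\quad\|\sigma\|_2\le C\|\nabla v\|_2 .
\end{equation}

Fix a real radial $\beta_0\in C_0^\infty$ equal to $1$ on the unit ball, and put $\beta(\xi)=|\xi|^2\beta_0(\xi/\epsilon)$. Let $b(y)$ be the modulus of the convolution kernel of $\beta(P)$. By scaling, $\int|y|^nb=C_n\epsilon^{2-n}$. We fix $\epsilon\le1/4$ so small that $\int|y|b\le1/4$ and that the proof of Lemma \ref{lem21} works. In particular $|\nabla\beta|\le1/4$.

Take a real radial $g\in C_0^\infty(B_\epsilon)$ with $\int g^2=1$, and let $g_u:=g(P-u)$. Then
\[
\int g_u^2\,du=1,\qquad\int g_u\,v\,g_u\,du=G*v,
\]
where $G=|\check g|^2$ is an even Schwartz probability density and $\widehat G$ has compact support. For $u\in U:=\{1/2\le|u|\le2\}$ we define $\nu:=u/|u|$ and
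\[
h_u(\xi):=|u|^2-1+2u\cdot(\xi-u)+\beta(\xi-u),\qquad H_u:=h_u(P)-v .
\]
The operator $H_u$ is self-adjoint on the domain of $u\cdot P$, and $h_u(P)g_u=(P^2-1)g_u$. Hence
\begin{equation}\label{split}
H:=P^2-1-G*v=A_+-A_-,
\end{equation}
where
\begin{align*}
A_+&:=\int_Ug_u(H_u)_+g_u\,du+\int_{|u|>2}g_u(P^2-1-v)g_u\,du,\\
A_-&:=\int_Ug_u(H_u)_-g_u\,du+\int_{|u|<1/2}g_u(1+v-P^2)g_u\,du .
\end{align*}
The last integrands satisfy
\begin{equation}\label{ell}
g_u(P^2-1-v)g_u\ge\tfrac12P^2g_u^2\ \ (|u|>2),\qquad g_u(1+v-P^2)g_u\ge\tfrac14g_u^2\ \ (|u|<\tfrac12).
\end{equation}
Thus $A_\pm\ge0$, and $A_-$ is bounded. Our substitute for the Fermi sea is
\[
\Pi:=\int_Ug_u\one(H_u<0)g_u\,du+\int_{|u|<1/2}g_u^2\,du,\qquad0\le\Pi\le1 .
\]
Its kinetic energy density is $\tau_\Pi(x):=\nabla_x\cdot\nabla_y\Pi(x,y)|_{y=x}$.

\begin{lem}\label{lem21}
For $u\in U$, $z\in\R^d$, $L\ge1$ and $\omega>0$,
\[
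\big\|\langle(x-z)/L\rangle^{-1}\one_{[-\omega,\omega]}(H_u)\big\|^2\le CL\omega .
\]
In particular, $0$ is not an eigenvalue of $H_u$.
\end{lem}

\noindent\textbf{Proof.} It suffices to treat $L\ge1/\epsilon$. Let $s=\nu\cdot(x-z)/L$ and $F=\arctan s$. Then $i[2u\cdot P,F]\ge L^{-1}\langle s\rangle^{-2}$. We have the elementary bound
\[
|\arctan s-\arctan s'|\le C|s-s'|(1+|s-s'|)\langle s\rangle^{-1}\langle s'\rangle^{-1}.
\]
With Schur's test it gives
\[
|\langle\psi,[\beta(P-u),F]\psi\rangle|\le\frac CL\int|y|(1+\epsilon|y|)b\,dy\ \|\langle s\rangle^{-1}\psi\|_2^2\le\frac{C\epsilon}L\|\langle s\rangle^{-1}\psi\|_2^2 .
\]
So $i[H_u,F]\ge(2L)^{-1}\langle s\rangle^{-2}$ for small $\epsilon$. On the range of $\one_{[-\omega,\omega]}(H_u)$, the expectation of $i[H_u,F]$ is at most $\pi\omega\|\psi\|_2^2$. \qed

\begin{lem}\label{lem22}
For $u\in U$, integers $n\ge1$, $s\le t$ and rapidly decaying $\psi\in L^2$,
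\[
\big\|(t/2-\nu\cdot x)_+^ne^{-i(t-s)H_u}\psi\big\|_2^2\le\big\|(s/2-\nu\cdot x)_+^n\psi\big\|_2^2+C_n(t-s)\|\psi\|_2^2 .
\]
\end{lem}

\noindent\textbf{Proof.} The operators $\beta(P-u)$ and $v$ are bounded on polynomially weighted $L^2$ spaces. The evolution therefore preserves these spaces, and the left side is differentiable in $t$, as one sees in the frame moving with velocity $2u$.

Put $\lambda=(t/2-\nu\cdot x)_+$. Since $2|u|\ge1$, we have $(\partial_t+2u\cdot\nabla)\lambda^{2n}\le-n\lambda^{2n-1}$. The commutator of $\lambda^{2n}$ with $\beta(P-u)$ is estimated by Schur's test. The derivative of the left side is then at most the expectation of
\[
-n\lambda^{2n-1}+2n\int b(y)|y|(\lambda+|y|)^{2n-1}dy .
\]
This polynomial in $\lambda\ge0$ has leading coefficient at most $-n/2$, so it is bounded above. \qed

\medskip
The next lemma says that the local quantities associated with $A_-$ and $\Pi$ are semiclassical to second order.

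\begin{lem}\label{lem23}
Let $(F,F^0)$ be one of the pairs
\[
\big(\rho_{A_-},e(1+v)\big),\quad\big(\rho_\Pi,r(1+v)\big),\quad\big(\tau_\Pi,\cTF\,r(1+v)^p\big),\quad(G*v,v).
\]
Then $|F-F^0|+|\nabla\rho_\Pi|\le C\sigma$. Moreover, for $w\in L^1\cap L^\infty$ with $\nabla w\in L^2$,
\begin{equation}\label{second}
\Big|\int w\,(F-F^0)\,dx\Big|\le C\big(\|\nabla w\|_2\|\nabla v\|_2+\|w\|_\infty\|\nabla v\|_2^2\big).
\end{equation}
\end{lem}

\noindent\textbf{Proof.} We claim that
\begin{equation}\label{taylor}
F(x)=F^0(x)+\int k\big(v(x),y\big)\big(v(x+y)-v(x)\big)dy+O(\sigma(x)^2),
\end{equation}
where $|k(a,y)|+|\partial_ak(a,y)|\le C_n\langle y\rangle^{-n}$ for all $n$. We claim the same for $F=\partial_j\rho_\Pi$, with $F^0=0$.

If $v$ is constant, then $F=F^0$, because $\int g_u^2du=1$. The function $G*v$ and the contributions of $|u|<1/2$ are affine in $v$ with Schwartz kernels. By translation we may take $x=0$. It remains to expand $\langle\phi',f(H_u)\phi\rangle$ uniformly in $u\in U$. Here $\phi,\phi'$ are $g_u\delta_0$ or its first derivatives, and $f(\lambda)$ is $\one(\lambda<0)$ or $\lambda_-$.

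Write $H_u=H^0-\tilde v$, with $a=v(0)$, $H^0=h_u(P)-a$ and $\tilde v=v-a$. Set $\phi_s=e^{-isH^0}\phi$ and $\phi_s'=e^{-isH^0}\phi'$. Since $|\nabla h_u-2u|\le1/4$, non-stationary phase gives
\begin{equation}\label{free}
|\phi_s(y)|+|\phi_s'(y)|\le C_n\langle d_s(y)\rangle^{-n},\qquad d_s(y):=\big(|y-2us|-|s|/2\big)_+ .
\end{equation}
Observe that $\langle y\rangle\le C\langle s\rangle\langle d_s(y)\rangle$. Also $(s/2-\nu\cdot y)_+\le d_s(y)$ for $s\ge0$, and $(\nu\cdot y-s/2)_+\le d_s(y)$ for $s\le0$.

For $t>0$, two applications of Duhamel's formula yield
\[
\langle\phi',e^{-itH_u}\phi\rangle=\langle\phi',\phi_t\rangle+e^{ita}\int\ell_t(y)\tilde v(y)\,dy-\iint_{0<s_1<s_2<t}\langle\psi',\psi\rangle\,ds_1ds_2,
\]
where
\[
e^{ita}\ell_t=i\int_0^t\overline{\phi'_{s-t}}\,\phi_s\,ds,\qquad\psi'=\tilde v\,\phi'_{s_2-t},\qquad\psi=e^{-i(s_2-s_1)H_u}\tilde v\,\phi_{s_1}.
\]
The function $\ell_t$ does not depend on $a$. Since $t/2\le d_s+d_{s-t}$ for $0<s<t$, \eqref{free} gives $|\ell_t(y)|\le C_nt\langle t\rangle^{-n}\langle y\rangle^{-n}$. For $t\le1$ we also have $\ell_t=it\overline{\phi'}\phi+O(t^2\langle y\rangle^{-n})$.

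Next, \eqref{free} and Lemma \ref{lem22} show that each of
\[
\|\psi\|_2,\quad\|\psi'\|_2,\quad\big\|(s_2/2-\nu\cdot y)_+^n\psi\big\|_2,\quad\big\|(\nu\cdot y-(s_2-t)/2)_+^n\psi'\big\|_2
\]
is at most $C_n\langle t\rangle^{(d+4)/2}\sigma(0)$. The two positive parts appearing here add up to at least $t/2$ at every $y$. Therefore $t^n|\langle\psi',\psi\rangle|\le C_n\langle t\rangle^{d+4}\sigma(0)^2$ for all $n$. The double integral is thus $O(t^2\langle t\rangle^{-n}\sigma(0)^2)$ for all $n$. Negative $t$ follows by complex conjugation.

We insert this expansion into
\[
\operatorname{sgn}\lambda=\lim_{T\to\infty}\frac1\pi\int_{-T}^T\frac{\sin t\lambda}t\,dt,\qquad|\lambda|=\frac1\pi\int_\R\frac{1-\cos t\lambda}{t^2}\,dt ,
\]
and use $\one(\lambda<0)=(1-\operatorname{sgn}\lambda)/2$ for $\lambda\ne0$ and $\lambda_-=(|\lambda|-\lambda)/2$. The integrals of the linear term, of its $a$-derivative and of the remainder converge absolutely. In the formula for $|\lambda|$ this uses the cancellation of the term $it\overline{\phi'}\phi$ between $t$ and $-t$. This proves \eqref{taylor}, and with it the pointwise bounds.

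For the four pairs in the statement, $k(a,\cdot)$ is even. Indeed, the reflection $y\mapsto-y$ exchanges the windows $u$ and $-u$. Up to $O(\sigma(x)^2)$, the linear term in \eqref{taylor} equals $\int I(x,y)\,dy$, where
\[
I(x,y)=\int_{v(x)}^{v(x+y)}k(a,y)\,da=-I(x+y,-y).
\]
Hence $\iint w(x)I=\frac12\iint(w(x)-w(x+y))I$. This is bounded by $C\|\nabla w\|_2\|\nabla v\|_2$, and \eqref{second} follows from \eqref{sigma}. \qed

\medskip
Now let $\chi\in H^1(\R^d)$ and $m\in L^1(\R^d)$ take values in $[0,1]$, and put
\[
\cR:=\|\nabla v\|_2^2+\|\nabla\chi\|_2^2+\|m-\chi^2\|_2^2 .
\]
For a density matrix with $\gamma\le m$, we define its excess energy by
\[
\cB(\gamma,m):=\Tr A_+\gamma+\Tr A_-(m-\gamma)\ \ge0 .
\]

\begin{lem}\label{lem24}
Every density matrix $\gamma\le m$ satisfies
\begin{equation}\label{basic}
\Tr H\gamma+\int m\,e(1+v)\,dx=\cB(\gamma,m)+O(\cR).
\end{equation}
The density matrix $\gamma_0:=\chi\Pi\chi\le\chi^2$ satisfies
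\begin{equation}\label{trial}
\Big|\Tr(P^2-1-v)\gamma_0+\int\chi^2e(1+v)\,dx\Big|+\cB(\gamma_0,\chi^2)\le C\cR .
\end{equation}
\end{lem}

\noindent\textbf{Proof.} By \eqref{split}, $\Tr H\gamma=\cB(\gamma,m)-\int m\rho_{A_-}$. Split $m=\chi^2+(m-\chi^2)$. Applying \eqref{second} to the first part, and the pointwise bound of Lemma \ref{lem23} to the second, gives \eqref{basic}.

Next,
\[
\Tr P^2\gamma_0=\int\big(\chi^2\tau_\Pi+\chi\nabla\chi\cdot\nabla\rho_\Pi+\rho_\Pi|\nabla\chi|^2\big)=\cTF\int\chi^2r(1+v)^p+O(\cR).
\]
By \eqref{second} with $w=\chi^2(1+v)$,
\[
\int(1+v)\rho_{\gamma_0}=\int\chi^2(1+v)r(1+v)+O(\cR).
\]
This bounds the first term in \eqref{trial}. Finally,
\[
\int(v-G*v)\chi^2\rho_\Pi=\int(v-G*v)\chi^2r(1+v)+O(\cR)=O(\cR).
\]
So \eqref{basic} with $m=\chi^2$ bounds the second term. \qed

\section{Stability of the Fermi Gas}

We keep the notation of Section 2 and assume $d\ge2$. Fix $q_0>0$ such that $|\widehat G(q)|\ge\widehat G(0)/2$ for $|q|\le q_0$. For a real Borel function $f$ with $|f|\le1$, let
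\[
T(f):=\int_Ug_uf(H_u)g_u\,du .
\]
This operator is supported on momenta $|\xi|\le9/4$. It is a compression of the direct integral of the operators $f(H_u)$, so $T(f)^2\le T(f^2)$.

The following lemma is the only place where the curvature of the Fermi sphere is used.

\begin{lem}\label{lem31}
Let $Q=Q^*$ satisfy $\|Q\|\le1$ and $\cQ:=\Tr\,Q(A_++A_-)Q<\infty$. Let $0<\omega\le1$, and let $f_1,f_2$ be supported in $\{\omega/2<|\lambda|\le\omega\}$ and $\{|\lambda|\le\omega\}$, respectively. Then $X=T(f_1)QT(f_2)$ satisfies
\[
\int_{|q|\ge q_0}|\widehat{\rho_X}(q)|^2dq\le C\omega^{1/(2d+8)}\big(\cQ+\|\nabla v\|_2^2\big).
\]
\end{lem}

\noindent\textbf{Proof.} Let $L=L_0\,\omega^{-1/(d+4)}$ with $L_0=1+4/q_0$.

\emph{Step 1: A local Hilbert--Schmidt bound.} Since $T(f_1)^2\le2\omega^{-1}(A_++A_-)$, we have
\[
\|T(f_1)Q\|_{\HS}^2+\|\nabla T(f_1)Q\|_{\HS}^2\le C\cQ/\omega .
\]
The operators $g_u$ and $\nabla g_u$ are convolutions with Schwartz functions. Lemma \ref{lem21} therefore gives, for every $z$ and $j=0,1$,
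\[
\|\langle(\cdot-z)/L\rangle^{-1}\nabla^jT(f_2)\|^2\le CL\omega .
\]
We apply this, with $z=x$, to the vectors $QT(f_1)\delta_x$ and their $x$-derivatives, and integrate in $x$. The result is
\begin{equation}\label{locHS}
\iint\frac{|X|^2+|\nabla_xX|^2+|\nabla_yX|^2}{\langle(x-y)/L\rangle^2}\,dxdy\le CL\cQ .
\end{equation}

\emph{Step 2: Localization.} Take a real Schwartz function $\zeta$ with $\int\zeta^4=1$ and $\widehat\zeta$ supported in the unit ball. Put
\[
\zeta_z=\zeta((\cdot-z)/L),\qquad Y_z=\zeta_zX\zeta_z,\qquad k_z=P^2-1-v(z).
\]
We claim that
\begin{equation}\label{Yz}
\int\Big(\|Y_z\|_{\HS}^2+L^2\|k_zY_z\|_{\HS}^2+L^2\|Y_zk_z\|_{\HS}^2\Big)\frac{dz}{L^d}\le CL\big(\cQ+\|\nabla v\|_2^2\big).
\end{equation}

We have $\int\zeta_z(x)^2\zeta_z(y)^2L^{-d}dz\le C\langle(x-y)/L\rangle^{-2}$, and likewise with derivatives of $\zeta$ in place of $\zeta$. So the first term is bounded by \eqref{locHS}. The same is true for the contribution of the commutator $[P^2,\zeta_z]$ to the other two terms, since it carries a factor $1/L$.

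It remains to let $k_z$ act on $X$. We use
\[
k_zT(f_1)=\omega\,T(\lambda f_1/\omega)+\int_Ug_u\big(v-v(z)\big)f_1(H_u)g_u\,du .
\]
By \eqref{locHS}, the first part contributes at most $CL^3\omega^2\cQ$ to \eqref{Yz}. For the second part, Lemma \ref{lem21} at scale $1$ gives
\[
\|f_1(H_u)(v-v(z))g_u\delta_x\|_2\le C\sqrt\omega\,\big(\sigma(x)+|v(x)-v(z)|\big),\qquad\|T(f_2)\delta_y\|_2\le C\sqrt\omega .
\]
After multiplication by $QT(f_2)$, its kernel is therefore bounded by $C\omega(\sigma(x)+|v(x)-v(z)|)$. It contributes at most
\[
CL^2\omega^2\iint\zeta_z(x)^2\big(\sigma(x)^2+|v(x)-v(z)|^2\big)dxdz\le CL^{d+4}\omega^2\|\nabla v\|_2^2 .
\]
The term $Y_zk_z$ is treated in the same way, with $f_2$ in place of $f_1$. Since $L^{d+4}\omega^2\le C$, \eqref{Yz} follows.

\emph{Step 3: Curvature.} Fix $|q|\ge q_0/2$ and write $k_z(\xi)=|\xi|^2-1-v(z)$. For $t>0$, the set of $|\xi|\le4$ with $|k_z(\xi)|\le t$ and $|k_z(\xi+q)|\le t$ has measure at most $Ct^{3/2}$. To see this, subtract the two conditions: the component of $\xi$ along $q$ lies in an interval of length $Ct$. Once that component is fixed, the length of the orthogonal component lies in an interval of length $\sqrt{2t}$. Summing over dyadic $t$ gives
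\[
\int_{|\xi|\le4}\frac{d\xi}{1+L^2k_z(\xi)^2+L^2k_z(\xi+q)^2}\le CL^{-3/2}.
\]
The momentum space kernel $\widehat Y_z$ is supported in $|\xi|,|\xi'|\le4$, and
\[
\widehat{\rho_{Y_z}}(q)=(2\pi)^{-d/2}\int\widehat Y_z(\xi+q,\xi)\,d\xi .
\]
The Cauchy--Schwarz inequality and \eqref{Yz} now yield
\[
\int\frac{dz}{L^d}\int_{|q|\ge q_0/2}|\widehat{\rho_{Y_z}}(q)|^2dq\le CL^{-1/2}\big(\cQ+\|\nabla v\|_2^2\big).
\]
Finally, $\rho_{Y_z}=\zeta_z^2\rho_X$. By Plancherel's theorem, $\int|\widehat{\rho_{Y_z}}|^2L^{-d}dz$ is the convolution of $|\widehat{\rho_X}|^2$ with a probability density supported in $|q|\le2/L\le q_0/2$. The lemma follows. \qed

\medskip
Set $\Psi(t):=\min\{t^2,|t|^p\}$. Since $1<p\le2$, we have $\Psi(s+t)\le4\Psi(s)+4\Psi(t)$, and
\begin{equation}\label{young}
|st|\le\eta\Psi(t)+C_\eta s^2\qquad\text{for }|s|\le1\text{ and }\eta>0 .
\end{equation}

\begin{lem}\label{lem32}
Assume $\|v\|_\infty\le1/16$. Then every density matrix $\gamma\le m$ satisfies
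\[
\Tr(P^2-1-v)\gamma+\int m\,e(1+v)\,dx\ \ge\ c\int\Psi\big(\rho_\gamma-m\,r(1+v)\big)dx-C\cR .
\]
\end{lem}

\noindent\textbf{Proof.} Write $\cB=\cB(\gamma,m)$, $\rho=\rho_\gamma$ and $\bar\rho=m\,r(1+v)$. The main task is to prove
\begin{equation}\label{coerc}
\int\Psi(\rho-\bar\rho)\,dx\le C(\cB+\cR).
\end{equation}

\emph{Step 1: Large momenta.} Let $\Lambda=\Lambda(P)$ be a smooth cutoff with values in $[0,1]$, equal to $1$ for $|\xi|\le3$ and to $0$ for $|\xi|\ge4$. Let $\rho^l$ and $\rho^h$ be the densities of $\Lambda\gamma\Lambda$ and $(1-\Lambda)\gamma(1-\Lambda)$.

By \eqref{ell}, $A_+\ge\frac12P^2\one(|P|\ge3)$. Together with \eqref{LT}, this gives $\int(\rho^h+(\rho^h)^p)\le C\cB$. Since $\rho^l\le C$, we have $|\rho-\rho^l|\le C\sqrt{\rho^h}+\rho^h$. Therefore
\begin{equation}\label{high}
\int\Psi(\rho-\rho^l)\,dx\le C\cB .
\end{equation}
It now suffices to show that the bounded function $f:=\rho^l-\bar\rho$ satisfies $\|f\|_2^2\le C(\cB+\cR)$.

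\emph{Step 2: Frequencies $|q|\le q_0$.} Let $\phi=t\,G*f$, with a small constant $t>0$ such that $\|\phi\|_\infty\le1/16$. Since $\widehat G$ has compact support, $\|\phi\|_{H^1}\le Ct\|G*f\|_2$.

We apply \eqref{basic} to the potential $v+\phi$, drop its nonnegative excess energy, and subtract the result from \eqref{basic} for $v$. Since $e'=r$, this gives
\[
\int(G*\phi)\rho\,dx-\int\phi\bar\rho\,dx\le\cB+C\cR+C\|\phi\|_{H^1}^2 .
\]
The left side equals
\[
t\|G*f\|_2^2+\int(G*\phi)(\rho-\rho^l)\,dx+\int\phi\,(G*\bar\rho-\bar\rho)\,dx .
\]
We use \eqref{young}, \eqref{high} and $\|G*\bar\rho-\bar\rho\|_2^2\le C\cR$ to obtain
\[
t\|G*f\|_2^2\le C(\cB+\cR)+Ct^2\|G*f\|_2^2 .
\]
For small $t$ we conclude that $\int_{|q|\le q_0}|\widehat f|^2\le C(\cB+\cR)$.

\emph{Step 3: Frequencies $|q|\ge q_0$.} Let $Q=\gamma-\gamma_0$, with $\gamma_0$ from Lemma \ref{lem24}. Then $\|Q\|\le1$, and
\[
Q^2\le2\gamma+2\gamma_0,\qquad Q^2\le3(m-\gamma)+3(\chi^2-\gamma_0)+3(m-\chi^2)^2 .
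\]
Pair the first bound with $A_+$ and the second with $A_-$. By \eqref{trial}, this gives $\cQ\le C(\cB+\cR)$.

Applying \eqref{high} to $\gamma_0$, whose density is bounded, and using Lemma \ref{lem23}, we get $\|\rho_{\Lambda\gamma_0\Lambda}-\bar\rho\|_2^2\le C\cR$. We may thus replace $f$ by $\rho_{\Lambda Q\Lambda}$.

Let $T_\omega=T(\one_{[-\omega,\omega]})$. Then
\[
\Lambda Q\Lambda-T_1QT_1=\Lambda(1-T_1)Q\Lambda+T_1Q(1-T_1)\Lambda .
\]
By \eqref{ell}, $(1-T_1)^2\le1-T_1\le4(A_++A_-)$. Both terms on the right therefore have squared Hilbert--Schmidt norm at most $4\cQ$. They are supported on bounded momenta, so their densities have squared $L^2$ norm at most $C\cQ$.

For $\omega=1,\frac12,\frac14,\dots$ we write
\[
T_\omega QT_\omega-T_{\omega/2}QT_{\omega/2}=(T_\omega-T_{\omega/2})QT_\omega+T_{\omega/2}Q(T_\omega-T_{\omega/2}).
\]
Lemma \ref{lem31} applies to the first term and to the adjoint of the second, and the resulting norms are summable over $\omega$. Moreover $|\rho_{T_\omega QT_\omega}|\le C\omega\to0$ by Lemma \ref{lem21}. Hence $\int_{|q|\ge q_0}|\widehat f|^2\le C(\cB+\cR)$, and \eqref{coerc} is proved.

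\emph{Step 4: Removing the smoothing.} Lemma \ref{lem23} gives $\|v-G*v\|_2^2\le C\cR$ and $\int(v-G*v)\bar\rho=O(\cR)$. By \eqref{basic},
\[
\Tr(P^2-1-v)\gamma+\int m\,e(1+v)\,dx\ge\cB-C\cR-\int(v-G*v)(\rho-\bar\rho)\,dx .
\]
The lemma follows from \eqref{coerc} and from \eqref{young} with small $\eta$. \qed

\subsection{Proof of Theorem \ref{th1}}

Write $\varrho=r(V)$, $\rho=\rho_\gamma$ and $\cF(\gamma):=\Tr(P^2-V)\gamma+\int e(V)$.

\emph{Step 1: The case $\rho\le M\varrho$.} For $M\ge1$ we show that
\begin{equation}\label{bounded}
\cF(\gamma)\ge c_1\int\cD(\rho|\varrho)\,dx-CM\,W(V),
\end{equation}
where $c_1>0$ and $C$ do not depend on $M$.

Choose $0\le\theta\in C_0^\infty(-1,1)$ with $\sum_{j\in\mathbb Z}\theta(\cdot-j)^2=1$. Put
\[
V_j=\exp(j/20),\qquad\chi_j=\theta(20\log V-j),\qquad E_j=\{|20\log V-j|<1\}.
\]
Let $v_j$ be $V/V_j-1$, truncated to the interval $[\exp(-1/20)-1,\exp(1/20)-1]$. Then $\|v_j\|_\infty\le1/16$, and $V=V_j(1+v_j)$ on $E_j$. The set $E_j$ has finite measure, and
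\begin{equation}\label{grad}
V_j^{d/2}\big(|\nabla\chi_j|^2+|\nabla v_j|^2\big)\le C\,\one_{E_j}|\nabla V^{d/4}|^2 .
\end{equation}
Since $\rho$ vanishes where $V$ does, the IMS formula reads
\[
\cF(\gamma)=\sum_j\Big(\Tr(P^2-V)\chi_j\gamma\chi_j+\int\chi_j^2e(V)\Big)-\int\rho\sum_j|\nabla\chi_j|^2 .
\]
By \eqref{grad}, the last integral is at most $CMW(V)$.

We rescale lengths by $V_j^{1/2}$ and apply Lemma \ref{lem32} with $v=v_j$, $\chi=\chi_j$ and $m=\chi_j^2$. The $j$th summand is at least
\[
cV_j^{1+d/2}\int\Psi\big(\chi_j^2V_j^{-d/2}(\rho-\varrho)\big)dx-C\int_{E_j}|\nabla V^{d/4}|^2dx .
\]
We have $\Psi(\chi_j^2t)\ge\chi_j^4\Psi(t)$, and $\varrho$ is comparable to $V_j^{d/2}$ on $E_j$. So the first term is at least $c\int\chi_j^4\cD(\rho|\varrho)$. Each point lies in at most two sets $E_j$, and $\sum_j\chi_j^4\ge1/2$ on $\{V>0\}$. Summing over $j$ gives \eqref{bounded}.

\emph{Step 2: The general case.} Write $\gamma=\sum_i|f_i\rangle\langle f_i|$, so that $f=(f_i)\in H^1(\R^d;\ell^2)$ and $|f|^2=\rho$. Let
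\[
R=\sqrt{M\varrho},\qquad S=\{|f|>R\},
\]
and let $\alpha=R/|f|$ on $S$ and $\alpha=1$ elsewhere. On $S$, with $n=f/|f|$,
\begin{align*}
|\nabla f|^2&=|\nabla|f||^2+|f|^2|\nabla n|^2,\\
|\nabla(\alpha f)|^2&=|\nabla R|^2+R^2|\nabla n|^2,\\
|\nabla((1-\alpha)f)|^2&=|\nabla|f|-\nabla R|^2+(|f|-R)^2|\nabla n|^2 .
\end{align*}
Consequently, almost everywhere in $\R^d$,
\[
|\nabla(\alpha f)|^2+\tfrac12|\nabla((1-\alpha)f)|^2\le|\nabla f|^2+2|\nabla R|^2 .
\]
Both $\alpha\gamma\alpha$ and $(1-\alpha)\gamma(1-\alpha)$ are therefore density matrices. We apply \eqref{bounded} to the first and \eqref{LT} to the second, and find
\begin{align*}
\cF(\gamma)\ge{}&c_1\int_{S^c}\cD(\rho|\varrho)-CM\,W(V)\\
&+\int_S\Big(c_1\cD(M\varrho|\varrho)+\tfrac12c_{\rm LT}(|f|-R)^{2p}-V\rho\Big).
\end{align*}
For large $M$ we have $\cD(M\varrho|\varrho)\ge\frac12R^{2p}$. The first two terms in the last integrand then add up to at least $c_2\rho^p$, with $c_2>0$ independent of $M$. On $S$ we also have $V\rho\le CM^{1-p}\rho^p$ and $\cD(\rho|\varrho)\le\rho^p$. Fixing $M$ large proves \eqref{main}. \qed

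\section{Eigenvalue Sums and Ground States}

\subsection{Proof of Theorem \ref{th2}}

Replacing $V$ by $\hbar^{-2}V$ reduces \eqref{weyl} and \eqref{locweyl} to the case $\hbar=1$. Apply Theorem \ref{th1} to $V_+$ and to the projections onto finitely many negative eigenfunctions of $-\Delta-V$. Since $V\le V_+$, Fatou's lemma gives
\begin{equation}\label{up}
\Tr(-\Delta-V)_-+\kappa_d\int\cD\big(\rho_1|r(V)\big)dx\le\int e(V)\,dx+C_dW(V).
\end{equation}

For the converse, construct $\chi_j,v_j$ from $V_+$ as in Subsection 3.1. Let $\Pi_j$ be the corresponding operator $\Pi$, scaled back to the original variables. Then $\gamma=\sum_{|j|\le J}\chi_j\Pi_j\chi_j$ is a density matrix supported in $\{V>0\}$. By \eqref{trial} and \eqref{grad},
\[
\Tr(-\Delta-V)_-\ge-\Tr(-\Delta-V)\gamma\ge\sum_{|j|\le J}\int\chi_j^2e(V)\,dx-CW(V).
\]
Letting $J\to\infty$ and combining with \eqref{up} proves \eqref{weyl} and \eqref{locweyl}.

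Finally, let $\Sigma(t)=\Tr(-\hbar^2\Delta-V-t)_-$. The number of negative eigenvalues lies between $(\Sigma(0)-\Sigma(-\hbar))/\hbar$ and $(\Sigma(\hbar)-\Sigma(0))/\hbar$. Under the additional assumptions, the derivative $\int r(V+t)$ of $\int e(V+t)$ is Lipschitz near $t=0$. So \eqref{weyl} shows that both quotients equal $\hbar^{-d}\int r(V)+O(\hbar^{1-d})$. \qed

\subsection{Proof of Theorem \ref{th3}}

By scaling we may assume $N/|\Omega|=r(1)$. Let $\gamma=\sum_i|u_i\rangle\langle u_i|$, so that $\gamma\le\one_\Omega$. With $h=P^2-1$, put
\[
B:=\Tr P^2\gamma-\cTF N^p|\Omega|^{-2/d}=\Tr h\gamma+e(1)|\Omega|=\Tr h_+\gamma+\Tr h_-(\one_\Omega-\gamma).
\]
Let $P_+=\one(|P|\ge2)$ and $P_-=\one(|P|\le1/2)$. Then
\[
\|P_+\one_\Omega P_-\|_{\HS}\le\|P_+\gamma\|_{\HS}+\|(\one_\Omega-\gamma)P_-\|_{\HS}\le C\sqrt B ,
\]
and hence $\int_{|q|\ge3}|\widehat{\one_\Omega}|^2\le CB$. With an even cutoff $\Lambda$ as in the proof of Lemma \ref{lem32}, the real function $w=\Lambda(P)\one_\Omega$ therefore satisfies
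\[
\|w-\one_\Omega\|_2^2\le CB,\qquad|w|+|\nabla w|\le C .
\]
The function $\varphi=w-w^2$ obeys $|\varphi|\le C|w-\one_\Omega|$. Its Fourier transform is supported in $|q|\le8$, so $\|\nabla\varphi\|_2\le8\|\varphi\|_2$. The identity $\nabla w=(1-2w)\nabla\varphi+4\varphi\nabla w$ then gives $\|\nabla w\|_2^2\le CB$.

We apply Lemma \ref{lem32} with $v=0$, $m=\one_\Omega$ and $\chi=\min\{w_+,1\}$. Here $\cR\le CB$, so
\begin{equation}\label{B1}
B\ge c\int_\Omega\cD\big(\rho_\gamma|r(1)\big)dx=c\Big(\int\rho_\gamma^p\,dx-N^p|\Omega|^{-2/d}\Big).
\end{equation}

Next, $\int|\varphi||\nabla w|\le CB$. By the coarea formula, there is $t\in(1/3,2/3)$ such that $E=\{w>t\}$ has perimeter at most $CB$. Also $|E\triangle\Omega|\le9\|w-\one_\Omega\|_2^2\le CB$. So either $B\ge c|\Omega|$, or $|E|\ge|\Omega|/2$ and the isoperimetric inequality gives $B\ge c|\Omega|^{1-1/d}$. Since $|\Omega|=N/r(1)$ and $N\ge1$, in both cases
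\[
B\ge cN^{1+1/d}|\Omega|^{-2/d}.
\]
Averaging this bound with \eqref{B1}, whose right side is nonnegative, proves \eqref{LY}. \qed

\subsection{Proof of Theorem \ref{th4}}

Constants may now depend on $a$ and on the nuclei, but not on $N$. Let $\vartheta=a/\cTF$, so that $K=(1-\vartheta)Z$. Put
\[
w_0=\min\{1,|x|^{-1}\},\qquad V=(Zw_0-\mu_N)_+,\qquad\varrho=r(V),\qquad\Lambda_N=\tfrac14Z^2(3N)^{1/3}.
\]
With $R=Z/\mu_N$, direct integration gives
\begin{gather*}
W(V)\le C\int_1^{\max\{R,1\}}s^{-3/2}(1-s/R)^{-1/2}ds\le C,\\
\int e(V)+\mu_NN\le\int e(Z/|x|-\mu_N)+\mu_NN=\Lambda_N .
\end{gather*}

Call $w$ a \emph{remainder} if it is $O(|x|^{-2})$ at infinity and bounded apart from finitely many Coulomb singularities. We have $\varrho\le C\langle x\rangle^{-3/2}$, and Young's inequality gives
\[
|w||\rho-\varrho|\le\eta\cD(\rho|\varrho)+C_\eta\big(|w|^{5/2}+w^2\varrho^{1/3}\big).
\]
Therefore every remainder satisfies
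\begin{equation}\label{rem}
\int|w|\rho\,dx\le\eta\int\cD(\rho|\varrho)\,dx+C_{\eta,w}\qquad\text{for all }\eta>0 .
\end{equation}

\emph{Lower bound.} Let $\gamma$ be a density matrix with trace $N$ and density $\rho$. By \eqref{Breg},
\[
\mathcal E_a(\gamma)=\cF(\gamma)-a\int\cD(\rho|\varrho)-(1-\vartheta)\int e(V)+\int\big((1-\vartheta)V-V_C\big)\rho .
\]
We have $(1-\vartheta)V\ge Kw_0-(1-\vartheta)\mu_N$, and $V_C-Kw_0$ is a remainder. Theorem \ref{th1} and \eqref{rem} thus give
\begin{equation}\label{low}
\mathcal E_a(\gamma)\ge-(1-\vartheta)\Lambda_N+\frac{\kappa_3-a}2\int\cD(\rho|\varrho)\,dx-C .
\end{equation}

\emph{Upper bound.} Let $\gamma$ project onto $N$ lowest eigenfunctions of $-\Delta-Z/|x|$, and let $\rho$ be its density. The eigenvalues are $-Z^2/(4n^2)$ with multiplicity $n^2$, so
\[
\Tr(-\Delta-Z/|x|)\gamma=-\Lambda_N+O(1).
\]
The proof of \eqref{low} applies with $a=0$ and with $Z/|x|$ in place of $V_C$. It shows that $\int\cD(\rho|\varrho)\le C$.

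By \eqref{Breg}, $a\rho^{5/3}\ge\vartheta(V\rho-e(V))$. Using also $V\ge Zw_0-\mu_N$, we get
\[
\mathcal E_a(\gamma)\le\Tr(-\Delta-Z/|x|)\gamma+\vartheta\Lambda_N+\int\big(Z/|x|-\vartheta Zw_0-V_C\big)\rho\,dx .
\]
The last bracket is a remainder, so \eqref{rem} gives $E_a(N)\le-(1-\vartheta)\Lambda_N+C$. Since $(1-\vartheta)\Lambda_N=\frac14KZ(3N)^{1/3}$, this and \eqref{low} prove \eqref{scott}.

For a minimizer, \eqref{low} now gives $\int\cD(\rho_N|\varrho)\le C$, and hence $\|\rho_N^{5/6}-\varrho^{5/6}\|_2\le C$. The functions $\varrho^{5/6}$ and $r(Z/|x|-\mu_N)^{5/6}$ differ only in the unit ball, where both are bounded in $L^2$. This proves the estimate on $\rho_N$. \qed

\end{document}
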